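\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\proof{\noindent{\bf Proof.}~}
\def\qed{{\hfill$\square$\medskip}}
\def\size{\mathop{\rm size}\nolimits}
\def\calp{{\mathcal P}}
\def\calq{{\mathcal Q}}
\def\calf{{\mathcal F}}
\def\cala{{\mathcal A}}
\def\calt{{\mathcal T}}
\def\E{{\mathbb E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Every countable group embeds in a uniformly Kazhdan group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We embed an arbitrary countable group in a two-generator simple group whose
Kazhdan constants, over all finite generating sets, are bounded below by an
absolute positive constant. No new torsion is created. Thus a group with
uniform property (T) may be torsion-free and need not satisfy any law.
\end{abstract}

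\section{Introduction}

The {\sf Kazhdan constant} of a group $\Gamma$ relative to a finite generating
set $S$ is
\[
\kappa(\Gamma,S)=\inf_{\pi,\xi}\ \max_{s\in S}\|\pi(s)\xi-\xi\|,
\]
where $\pi$ runs over the unitary representations without nonzero invariant
vectors and $\xi$ over the unit vectors. Let $\kappa(\Gamma)$ be the infimum of
$\kappa(\Gamma,S)$ over all finite generating sets. The group has {\sf property
(T)} if $\kappa(\Gamma,S)>0$, and it is {\sf uniformly Kazhdan} if
$\kappa(\Gamma)>0$. For an infinite group the latter property implies uniform
exponential growth.

A.~Lubotzky asked whether property (T) is always uniform \cite{Lub}.
T.~Gelander and A.~\.Zuk found counterexamples \cite{GZ}, and it is now known
that $\kappa$ vanishes for all infinite hyperbolic groups \cite{Osin} and all
infinite finitely generated linear groups \cite{LY}. To our knowledge, the only
infinite uniformly Kazhdan groups in the literature come from the construction
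of D.~Osin and D.~Sonkin \cite{OS}. They satisfy a law $x^n=1$, and the authors
point out that their method cannot do without it. This left open whether a
uniformly Kazhdan group can be free of laws, and in particular whether it can
contain a nonabelian free group. We show that there is no restriction on its
subgroups at all.

\begin{theorem}\label{embed}
There is $\varepsilon>0$ such that every countable group $P$ embeds in an
infinite two-generator simple group $\Gamma$ with
$\kappa(\Gamma)\geq\varepsilon$. Every element of finite order in $\Gamma$ is
conjugate into $P$. In particular, $\Gamma$ is torsion-free if $P$ is.
\end{theorem}

The same construction applies to torsion-free hyperbolic groups, to
torsion-free geometrically finite groups of isometries of pinched Hadamard
manifolds, and to actions on spaces other than Hilbert space.

\begin{theorem}\label{quot}
Let $G$ be a finitely generated noncyclic torsion-free group, hyperbolic
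relative to a finite, possibly empty, family of proper infinite subgroups. Then
$G$ has an infinite simple torsion-free quotient $\Gamma$ with
$\kappa(\Gamma)>0$ in which these subgroups embed. If the family is empty, any
two noncommuting elements generate $\Gamma$.
\end{theorem}

\begin{theorem}\label{fixed}
The groups $\Gamma$ of Theorems \ref{embed} and \ref{quot} can be chosen with
the following property. Let $\Gamma$ act by isometries on a space $Z$ which is
a Hadamard manifold or an $L^p$-space, $1<p<\infty$. Then for every finite
generating set $S$ and every $z\in Z$ there is a $\Gamma$-fixed point at
distance at most $C\max_{s\in S}|sz-z|$ from $z$. The constant $C$ depends only
on $\Gamma$ and, in the second case, on $p$.
\end{theorem}

The proof starts from the dichotomy by which R.~Alperin and G.~Noskov
\cite{AN}, extending work of M.~Koubi \cite{Koubi}, proved uniform exponential
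growth of geometrically finite groups. If a set of isometries moves every point
far, it yields a short hyperbolic element, and separation of axes then yields
short generators of a free group. The remaining nonelementary sets have small
displacement at a point of the neutered space, so they are finite in number up
to conjugacy.

We turn this dichotomy into an induction step. For each of the finitely many
pairs of small displacement we take a free subgroup with short generators and
impose on it the relations of a randomly labelled expander, as in M.~Gromov's
random groups \cite{Gromov,AD,Sil}. This gives the pair a definite Kazhdan
constant. The quotient again acts on a hyperbolic space, so the step can be
repeated. The difficulty is that the new relations may destroy the short free
subgroups of the pairs not yet treated. The main point of the paper (Lemma
\ref{avoid} and Theorem \ref{step}) is that these subgroups can be chosen to
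survive, with \emph{no} loss in the constants.

The closest earlier results are the following.

\begin{theorem}{\rm\cite{OS}}
Every nonelementary torsion-free hyperbolic group with property (T) has an
infinite uniformly Kazhdan quotient of finite exponent.
\end{theorem}

\begin{theorem}{\rm\cite{LY,GLY}}
If $\Gamma$ is an infinite finitely generated linear group, then
$\kappa(\Gamma)=0$. Generating sets of bounded cardinality suffice to show this.
\end{theorem}

Osin and Sonkin also ask for an infinite residually finite group with
$\kappa>0$. Our groups are simple, and we do not answer that question. In the
direction opposite to Theorem \ref{embed}, R.~Sauer and E.~Schesler embed every
countable group in a Kazhdan group of nonuniform exponential growth \cite{SS}.
X.~Legaspi and M.~Steenbock \cite{LS}, following \cite{CS}, use the dichotomy
between small and large displacement to carry uniform growth to small
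cancellation quotients. Their bound loses a constant factor in each quotient,
which we cannot afford. The construction of simple groups as limits of
hyperbolic and relatively hyperbolic groups goes back to \cite{Ols,Osin2}.
Sections 2--5 consist of known techniques (see \cite{AN,AL,BF,Koubi}), with
proofs in the form that we need.

\section{Preliminaries on $\delta$-hyperbolic spaces}

We write $|x-y|$ for the distance and $(x\cdot y)_w$ for the Gromov product. A
space is {\sf $\delta$-hyperbolic} if
$(x\cdot y)_w\geq\min\{(x\cdot z)_w,(z\cdot y)_w\}-\delta$ for all $x,y,z,w$.
Let $X$ be geodesic and $\delta$-hyperbolic. Its triangles are $4\delta$-thin,
and the distance from $z$ to $[x,y]$ is at most $(x\cdot y)_z+4\delta$. For
these facts, for nearest point projections, and for the stability and the
local-to-global property of quasigeodesics we refer to \cite{CDP}.

The {\sf translation length} of an isometry $g$ is $\|g\|=\lim|g^nx-x|/n$, and
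$g$ is {\sf hyperbolic} if $\|g\|>0$. The {\sf size} of a finite set $S$ of
isometries is
\[
\size(S)=\inf_{x\in X}\max_{s\in S}|sx-x|.
\]

\begin{theorem}\label{bochi}{\rm(\cite{BF}, Theorem 1.4)}
There is an absolute constant $c_1$ such that for every finite set $S$ of
isometries of $X$ some $g\in S\cup S^2$ satisfies $\|g\|\geq\size(S)-c_1\delta$.
\end{theorem}

\begin{lemma}\label{chain}{\sf (Broken lines)}
Suppose that the points $o_0,\dots,o_n$ satisfy
$(o_{j-1}\cdot o_{j+1})_{o_j}\leq c$ and $|o_{j-1}-o_j|>2c+2\delta$ for all $j$.
Then $(o_0\cdot o_{j+1})_{o_j}\leq c+\delta$ for all $j$, and so
$|o_0-o_n|\geq\sum_j(|o_{j-1}-o_j|-2c-2\delta)$.
\end{lemma}

\proof By induction,
$(o_0\cdot o_{j-1})_{o_j}=|o_{j-1}-o_j|-(o_0\cdot o_j)_{o_{j-1}}>c+\delta$.
By hyperbolicity, the smaller of $(o_0\cdot o_{j-1})_{o_j}$ and
$(o_0\cdot o_{j+1})_{o_j}$ is at most $c+\delta$. \qed

\begin{lemma}\label{powers}{\sf (Powers)}
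Let $g$ be an isometry, $x\in X$, and $z$ the midpoint of $[x,gx]$. Then
$\|g\|\geq|g^2x-x|-|gx-x|-2\delta$, and for $n\geq1$
\[
|gz-z|\leq\|g\|+6\delta,\qquad |g^nx-x|\leq|gx-x|+n(\|g\|+6\delta).
\]
\end{lemma}

\proof Put $d=|gx-x|$ and $c=(x\cdot g^2x)_{gx}$. The first inequality reads
$\|g\|\geq d-2c-2\delta$, and follows from Lemma \ref{chain} for the points
$g^jx$. Thinness of the triangle $x,gx,g^2x$ gives
$|gz-z|\leq\max\{d-2c,0\}+4\delta$, whence the second. The third follows from
the second. \qed

\begin{lemma}\label{shift}{\sf (Shifts)}
Suppose that $g$ moves both ends of a geodesic $\gamma:[0,\Lambda]\to X$ by at
most $r$. Then there is $\tau\in[-r,r]$ such that
\[
|g^{\pm1}\gamma(t)-\gamma(t\pm\tau)|\leq8\delta,\qquad 2r\leq t\leq\Lambda-3r.
\]
Every point of $\gamma$ is moved by at most $7r+8\delta$. If $\Lambda\geq7r$,
then $|\tau|$ differs from $\|g\|$ by at most $26\delta$.
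\end{lemma}

\proof Let $x=\gamma(0)$, $y=\gamma(\Lambda)$ and $\tau=|x-gy|-\Lambda$. Both
$(x\cdot gx)_{gy}$ and $(y\cdot gy)_x$ are at least $\Lambda-r$. So for
$r\leq t\leq\Lambda-2r$ the points $g\gamma(t)$ and $\gamma(t+\tau)$ are
$4\delta$-close to the point of $[x,gy]$ at distance $t+\tau$ from $x$. This
gives the displayed inequalities. The points not covered by them are within
$3r$ of an end, so they are moved by at most $7r$. If $\Lambda\geq7r$, then $g$
moves $\gamma(3r)$ by at most $|\tau|+8\delta$ and $g^2$ moves it by at least
$2|\tau|-16\delta$. Now apply Lemma \ref{powers}. \qed

\begin{definition}{\rm
The {\sf letters} of a tuple of isometries are its members and their formal
inverses. The tuple is {\sf $L$-Schottky} (at $o\in X$) if for all distinct
letters $s,s'$
\[
L\leq|so-o|\leq2L,\qquad (so\cdot s'o)_o+\delta\leq L/100.
\]}
\end{definition}

\begin{lemma}\label{schottky}
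Let $w=s_1\cdots s_n$ be a reduced word in a tuple which is $L$-Schottky at
$o$. Then $2Ln/3\leq|wo-o|\leq2Ln$. Let $\gamma$ be a geodesic from
$o=\gamma(0)$ to $wo$, let $o_j=s_1\cdots s_jo$, let $z_j$ be a midpoint of
$[o_{j-1},o_j]$, and let $t_j=|z_j-o|$. Then
\[
L/2\leq t_{j+1}-t_j\leq2L,\qquad |z_j-\gamma(t_j)|\leq12\delta,
\]
and $\gamma(t_1),\gamma(t_n)$ are within $L$ of the respective ends of $\gamma$.
\end{lemma}

\proof By Lemma \ref{chain}, $(o\cdot z)_{o_{j-1}}\leq L/100$ for
$z\in[o_{j-1},o_j]$. Thus $|z-o|$ differs from $|o_{j-1}-o|+|z-o_{j-1}|$ by at
most $L/50$, which gives the estimates for $|wo-o|$ and for the $t_j$. It also
gives $(o_{j-1}\cdot o)_{z_j}>2\delta$, and by symmetry
$(o_j\cdot wo)_{z_j}>2\delta$. Since $(o_{j-1}\cdot o_j)_{z_j}=0$, two
applications of hyperbolicity show that $(o\cdot wo)_{z_j}\leq2\delta$. Hence
$z_j$ is $6\delta$-close to $\gamma$, and $12\delta$-close to $\gamma(t_j)$.
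\qed

\section{Groups acting with cusps}

Let a finitely generated group $G$ act by isometries on a geodesic
$\delta$-hyperbolic space $X$ with base point $x_0$, where $\delta>0$. Put
$|g|=|gx_0-x_0|$. The action is {\sf proper} if $\{g:|g|\leq r\}$ is finite for
every $r$. The space need not be locally compact. We isolate the features of a
geometrically finite action that will be carried through the induction.

\begin{definition}\label{cusps}{\rm
An {\sf action with cusps} is a proper action together with a conjugation
invariant, possibly empty, family $\calp$ of nontrivial subgroups of $G$ such
that:

(a) distinct members of $\calp$ meet trivially, and $gPg^{-1}\cap P=1$ whenever
$P\in\calp$ and $g\notin P$;

(b) a nontrivial element is nonhyperbolic if and only if it lies in a member of
$\calp$;

(c) for every $r$ there is $r'$ such that, if $x$ is at distance more than $r'$
from $Gx_0$, then the elements moving $x$ by at most $r$ all lie in one member
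of $\calp$.}
\end{definition}

A neighbourhood of $Gx_0$ plays the part of the neutered space. A group as in
Theorem \ref{quot} acts with cusps on its cusped Cayley graph, $\calp$ being the
family of conjugates of the peripheral subgroups \cite{Bow,GM}. Indeed, (a) and
(b) are standard in the absence of torsion, and a point far from the orbit lies
deep in a horoball.

Until the end of Section \ref{random} we fix an action with cusps. For a
hyperbolic $g$ let $E(g)$ be the stabilizer of its pair of fixed points at
infinity. As for any proper action, $E(g)$ is virtually cyclic, and $g,h$ have
no common fixed point at infinity unless $E(g)=E(h)$; see \cite{Cou2}. We call
the groups $E(g)$ and the members of $\calp$ {\sf maximal elementary}. Their
subgroups, and the trivial group, are {\sf elementary}. A pair $(a,b)$ is
elementary if $\langle a,b\rangle$ is.

\begin{lemma}\label{elem}
1) Each $E(g)$ is infinite cyclic or infinite dihedral. Maximal elementary
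subgroups are self-normalizing, and two distinct ones have at most two common
elements.

2) Centralizers of nontrivial elements, cyclic subgroups and dihedral subgroups
are elementary. If $G$ is nonelementary, so is every nontrivial normal subgroup.

3) If $\langle S\rangle$ is nonelementary, then $S\cup S^2$ contains a
nonelementary pair.
\end{lemma}

\proof The centralizer of a hyperbolic $g$ lies in $E(g)$. By (a) and (b), the
centralizer of any other nontrivial element lies in a member of $\calp$. In
particular, abelian subgroups are elementary. A finite normal subgroup of $E(g)$
commutes with a power of $g$, so it is trivial. Hence $E(g)$ is cyclic or
dihedral. Its elements $h$ of infinite order are hyperbolic with $E(h)=E(g)$,
and together with (a) and (b) this gives 1).

By 1), an elementary subgroup of order greater than 2 lies in a unique maximal
one, which contains its normalizer. A normal subgroup of order 2 is central.
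These two remarks give 2). If some $f\in S\cup S^2$ has $f^2\neq1$, pair it
with an element of $S$ outside the maximal elementary subgroup containing $f$.
Otherwise $\langle S\rangle$ is abelian. This gives 3). \qed

\begin{lemma}\label{finite}{\sf (Small pairs are finite up to conjugacy)}
For every $r$ there are finitely many conjugacy classes of nonelementary pairs
of size at most $r$. The translation lengths of hyperbolic elements are bounded
away from zero.
\end{lemma}

\proof By (c), a point moved at most $r+1$ by a nonelementary pair is at bounded
distance from some $gx_0$. Conjugation by $g$ takes the pair into a finite set.
A hyperbolic element with translation length at most $\delta$ moves some point
by at most $7\delta$ (Lemma \ref{powers}). For the same reason there are
finitely many conjugacy classes of such elements. \qed

\begin{lemma}\label{tuples}
Let $U\leq G$ be nonelementary, $s\in G$ and $m\geq2$. For arbitrarily large $L$
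there is an $L$-Schottky tuple $(y_0,\dots,y_m)$ with $y_0\in UsU$ and
$y_1,\dots,y_m\in U$.
\end{lemma}

\proof We may assume that $U=\langle a,b\rangle$. Suppose that $U$ has no
hyperbolic element. By Theorem \ref{bochi}, every finite subset of $U$
containing $a,b$ moves some point by at most $(c_1+1)\delta$. By (c) this point
is at bounded distance from $Gx_0$, so the subset has bounded cardinality. Thus
$U$ is finite, and it is partitioned by the proper malnormal subgroups $U\cap P$,
$P\in\calp$. The conjugates of one such nontrivial subgroup cover at least
$|U|/2$ nontrivial elements, but not all of them. So neither one conjugacy
class nor several can form a partition, a contradiction.

Take $g\in U$ with $\|g\|\geq100\delta$, and let $h$ be its conjugate by an
element of $U\setminus E(g)$. The groups $E(g^jhg^{-j})$ are pairwise distinct.
Among the $g^jhg^{-j}$ choose distinct $g_{-1},g_0,\dots,g_m$ with
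$E(g_{-1})\neq E(sg_0s^{-1})$. Put $y_0=g_{-1}^nsg_0^n$ and $y_j=g_j^{2n}$ for
$j\geq1$. As $n\to\infty$, the product $(g_{-1}^{-n}x_0\cdot sg_0^nx_0)_{x_0}$
stays bounded. Therefore the points $y_j^{\pm1}x_0$ converge to $2m+2$ distinct
points at infinity, and their Gromov products stay bounded. By Lemma
\ref{powers}, $|y_j|$ lies between $2n\|g\|$ and $2.2\,n\|g\|$ up to a bounded
error. Take $L=1.5\,n\|g\|$. \qed

\section{Separation of axes}

\begin{definition}{\rm
Let $\sigma\geq\delta$. The action is {\sf $\sigma$-separated} if no
nonelementary pair moves each of two points at distance $\sigma$ by at most
$128\delta$.}
\end{definition}

\begin{lemma}\label{sigma}
The action is $\sigma$-separated for some $\sigma$.
\end{lemma}

\proof Suppose that a nonelementary pair moves $x$ by at most $128\delta$. As in
Lemma \ref{finite}, $x$ is at bounded distance from a point $gx_0$, where $g$
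conjugates the pair into a fixed finite set. The pair has trivial centralizer by
Lemma \ref{elem}, so there are finitely many such $g$. Hence the set of such $x$
is bounded. Its diameter depends only on the conjugacy class of the pair, and
there are finitely many classes. \qed

\begin{lemma}\label{separation}{\sf (Separation of axes)}
Let the action be $\sigma$-separated. If $g$ and $h$ move each of two points at
distance $\Lambda\geq21r+\sigma$ by at most $r$, then $(g,h)$ is elementary.
\end{lemma}

\proof Let $\gamma$ join the two points, and let $f=[g,h]$. Let $S$ consist of
the conjugates of $f$ by words of length at most 2 in $g,h$. These are words of
length at most 8 with zero exponent sums. By Lemma \ref{shift} they move
$\gamma(t)$ by at most $64\delta$ for $10r\leq t\leq\Lambda-11r$. So all pairs
in $S\cup S^2$ are elementary, and $\langle S\rangle$ is elementary.

Put $U=\langle f,gfg^{-1},hfh^{-1}\rangle$. If $|U|\leq2$, then either $g$ and
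$h$ commute or they centralize $f\neq1$, and we are done. Otherwise let $M$ be
the maximal elementary subgroup containing $S$. Since $M\cap gMg^{-1}$ contains
$gUg^{-1}$, Lemma \ref{elem} gives $g\in M$. Likewise $h\in M$. \qed

\section{Uniform free subgroups}

\begin{definition}{\rm
A finite tuple in $G$ is {\sf $D$-straight} with {\sf speed} $\ell>0$ if it
freely generates a free group $F$ and, for some constant $C$,
\[
\ell\,|w|_F-C\leq|w|\leq D\ell\,|w|_F+C,\qquad w\in F.
\]
Here $|w|_F$ is the word length. A pair $(a,b)$ is {\sf $(N,D)$-free} if some
two words of length at most $N$ in $a,b$ form a $D$-straight pair.}
\end{definition}

Being $D$-straight is not affected by conjugation, by a change of base point, or
by rescaling $X$. Nontrivial elements of $F$ are hyperbolic, so straight pairs
are nonelementary. By Lemma \ref{schottky}, an $L$-Schottky tuple is
$3$-straight with speed $2L/3$. Put $c_0=2c_1+10^5$.

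\begin{lemma}\label{large}{\sf (Large pairs give short Schottky pairs)}
Let the action be $\sigma$-separated, and let $(a,b)$ be a nonelementary pair of
size $\lambda\geq c_0\sigma$. There are a word $g$ of length at most 2 in $a,b$
and $s\in\{a,b\}$ such that $\lambda/2\leq\|g\|\leq2\lambda$ and
$(g^n,sg^ns^{-1})$ is $n\|g\|$-Schottky for all $n\geq10^6$.
\end{lemma}

\proof Theorem \ref{bochi} provides $g$, and $\|g\|\geq10^4\sigma\geq10^4\delta$.
Choose $s\in\{a,b\}$ outside $E(g)$ and put $h=sgs^{-1}$. The pair $(g,h)$ is
nonelementary. Let $o$ be moved at most $\lambda+\delta$ by $a$ and $b$. Then
$g$ and $h$ move $o$ by at most $r=10\|g\|$. By Lemma \ref{powers},
\[
n\|g\|\leq|g^no-o|\leq n\|g\|+r+6n\delta,\qquad
(g^no\cdot g^{-n}o)_o\leq r+6n\delta,
\]
and the same holds for $h$.

Let $c=(g^{\pm n}o\cdot h^{\pm n}o)_o$, with any choice of signs. The point $y$
of $[o,g^{\pm n}o]$ at distance $c$ from $o$ is $4\delta$-close to
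$[o,h^{\pm n}o]$. By Lemma \ref{shift} for these two segments, both $g$ and $h$
move $y$ by at most $7r+16\delta\leq8r$. Lemma \ref{separation} gives
$c\leq168r+\sigma\leq1700\|g\|$. For $n\geq10^6$ these estimates imply the
Schottky inequalities. \qed

\begin{lemma}\label{start}
There are $N_0,D_0$ such that every nonelementary pair is $(N_0,D_0)$-free.
\end{lemma}

\proof Apply Lemma \ref{large} to the pairs of size at least $c_0\sigma$, and
Lemma \ref{tuples} to the finitely many remaining conjugacy classes. \qed

\section{Random graphs}\label{random}

Fix numbers $D,B,T\geq1$ and $0<\Delta\leq1$. Put
\[
B_1=10^5B,\qquad A=100(T+B_1),\qquad
\alpha=\frac{\Delta}{10^5D},\qquad\beta=\frac{\alpha}{2D},
\]
and choose an integer $m=m(D,B,T,\Delta)$ such that
\begin{equation}\label{m}
13\cdot144^{2A}\,(20/m)^{\beta/4}<1.
\end{equation}
Note that $m$ does not depend on the action.

Suppose that we are given finitely many $D$-straight tuples, indexed by $i$,
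with speeds $\ell_i$, generating free groups $F_i$. Each is either of the
{\sf first kind} $(y_1,\dots,y_m)$ or of the {\sf second kind}
$(y_0,y_1,\dots,y_m)$. Let $R$ be a large parameter and put $n_i=R/\ell_i$.

To each tuple we attach a graph $\Theta_i$ of girth at least $An_i$ with at most
$12^{An_i}$ vertices. For the second kind it is a cycle. For the first kind it
is a $6$-regular Ramanujan graph. Indeed, by \cite{LPS}, for every large prime
$l\equiv1\pmod4$ there is such a graph with at most $l^3$ vertices and girth at
least $2\log_5l$, and we take $l$ between $5^{An_i/2}$ and twice this number.

Orient the edges and label them independently and uniformly by
$y_1^{\pm1},\dots,y_m^{\pm1}$, except that one edge of each cycle is labelled
$y_0$. Reversing an edge inverts its label. Thus each path has a label in $F_i$.
A path in $\Theta_i$ is {\sf short} if it has no backtracking and fewer than
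$An_i/2$ edges. A short path is embedded and is determined by its ends. Given a
finite symmetric set $\Omega\subset G$, we write $f\sim f'$ if
$f\in\Omega f'\Omega$.

\begin{lemma}\label{prob}
Fix $\Omega$ and an integer $q$. With probability tending to 1 as $R\to\infty$,
the following hold.

{\rm(R1)} The label of a short path in $\Theta_i$ with $t\geq\beta n_i$ edges
has word length at least $t/4$ in $F_i$.

{\rm(R2)} Let $p\subset\Theta_i$ and $p'\subset\Theta_j$ be short paths without
a common edge, where $n_j\leq n_i$ and $p$ has at least $\beta n_i$ edges. Let
$f$ be a product of at most $n_i$ factors which take at most 12 values, each of
them $\sim$ the label of a subpath of $p'$. Then the label of $p$ is not
$\sim f$.

{\rm(R3)} In each graph of the first kind and for each $t\leq q$, every word of
length $t$ in the $2m$ letters, reduced or not, is read on a proportion between
$\frac12(2m)^{-t}$ and $2(2m)^{-t}$ of the nonbacktracking paths of length $t$.
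\end{lemma}

\proof By \cite{Kesten}, the averaging operator of
$y_1^{\pm1},\dots,y_m^{\pm1}$ on $\ell^2(F_i)$ has norm at most
$\omega=\sqrt{2/m}$. So the label of a short path with $t$ edges takes a
prescribed value with probability at most $\omega^{t-1}$. This label is
independent of the labels outside the path. The graph $\Theta_i$ has at most
$144^{An_i}$ short paths.

A given path violates (R1) with probability at most
$(2m+3)^{t/4}\omega^{t-1}\leq\omega^{-1}(20/m)^{\beta n_i/4}$. In (R2), once the
labels on $p'$ are known, the number of forbidden labels for $p$ is at most
$|\Omega|^2(|\Omega|An_i)^{24}13^{n_i}$, and each has probability at most
$\omega^{\beta n_i-1}$. For given $i,j$ there are at most $144^{2An_i}$ pairs
$p,p'$. In both cases (\ref{m}) shows that the total probability tends to zero.

In (R3) the expected proportion is $(2m)^{-t}$. Each path of length $t$ shares
an edge with a bounded number of others, so the variance of the proportion tends
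to zero. \qed

Below, $R$ is large and the labelling satisfies (R1)--(R3). We write $O(1)$ for
a bound that depends on the action and on the given tuples, but not on $R$ or
the labelling, and we say {\sf near} for ``at distance $O(1)$''. In a hypothesis
this bound is arbitrary but fixed in advance. We take
$\Omega=\{g:|g|\leq C\}$, with $C$ larger than the finitely many bounds $O(1)$
that occur in the proofs. None of them depends on $\Omega$.

Let $\calt_i$ be the universal cover of $\Theta_i$, with a base vertex. For a
vertex $\nu$ let $\varphi(\nu)\in F_i$ be the label of the path from the base
vertex to $\nu$. Let $H_i\leq F_i$ be the image of $\pi_1(\Theta_i)$, and let
$W_i$ be the set of all points $\varphi(\nu)x_0$. It is a finite union of
$H_i$-orbits.

\begin{lemma}\label{embedtree}
If $\nu,\nu'\in\calt_i$ are at distance $t\geq\beta n_i$, then
$\varphi(\nu),\varphi(\nu')$ are at distance at least $t/8$ in $F_i$. Hence
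$H_i\cong\pi_1(\Theta_i)$, and $\|h\|\geq AR/8$ for all $h\in H_i\setminus\{1\}$.
\end{lemma}

\proof For $t<An_i/2$ use (R1). Otherwise cut the path into pieces with between
$8\beta n_i$ and $20\beta n_i$ edges, and map the cut points to the Cayley tree
of $F_i$. Let $c$ be the Gromov product at the image of a cut point. Each of the
two adjacent pieces has a vertex that maps to the centre of the corresponding
tripod. The path between these vertices has trivial label and at least $2c$
edges, so $2c<\beta n_i$ by (R1). By (R1) and Lemma \ref{chain}, a piece with
$t'$ edges contributes at least $t'/4-\beta n_i\geq t'/8$ to the distance. For
the last assertion, a nontrivial element of $\pi_1(\Theta_i)$ translates a line
of $\calt_i$ by at least $An_i$. \qed

\begin{lemma}\label{read}{\sf (Reading a geodesic)}
Let $\gamma:[0,\Lambda]\to X$ be a geodesic with ends near $W_i$. There are a
geodesic path in $\calt_i$ and a monotone map $t\mapsto\nu(t)$ to its vertices
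such that $\varphi(\nu(t))x_0$ is near $\gamma(t)$. In particular $W_i$ is
$O(1)$-quasiconvex. If $J=[t,t']$ has length at least $\alpha R$, the subpath
$p_J$ from $\nu(t)$ to $\nu(t')$ has between $\beta n_i$ and $9(t'-t)/\ell_i$
edges. If moreover $t'-t\leq B_1R$, it projects to a short path.
\end{lemma}

\proof Join in $\calt_i$ two vertices whose images are near the ends of
$\gamma$. The image of this path in the Cayley tree of $F_i$ visits all the
vertices $f_0,\dots,f_k$ of the geodesic between its ends, and the first visits
occur in this order. The points $f_jx_0$ form a quasigeodesic, so they are near
$\gamma$. Given $t$, take the least $j$ with $|f_jx_0-\gamma(0)|\geq t$, or
$j=k$ if there is none, and let $\nu(t)$ be the first visit to $f_j$. The label
of $p_J$ moves $x_0$ by $t'-t+O(1)$. The bounds on the number of edges follow
from straightness and Lemma \ref{embedtree}. \qed

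The next lemma is a version of the small cancellation property of Gromov's
random graphs \cite{Gromov,AD}.

\begin{lemma}\label{overlap}{\sf (Small overlaps)}
If a geodesic $\gamma$ of length $\Delta R$ has its ends near both $W_i$ and
$gW_j$, where $g\in G$, then $i=j$ and $g\in H_i$.
\end{lemma}

\proof By symmetry assume $n_j\leq n_i$. Read $\gamma$ in $\calt_i$ and
$g^{-1}\gamma$ in $\calt_j$. For an interval $J$ of length $\alpha R$ we get two
paths $p_J,p'_J$ whose labels are related by $\sim$. By (R2) their projections
share an edge. Thus $i=j$, and there are a vertex $\mu$ of $p_J$ and $h\in H_i$
such that $h\mu$ lies on $p'_J$. Both paths have at most $9\alpha n_i$ edges, so
$\varphi(\mu)x_0$ and $gh\varphi(\mu)x_0$ are within $9D\alpha R+O(1)$ of each
end of $\gamma(J)$. Therefore $gh$ moves these ends by at most
\[
r=20D\alpha R=\Delta R/5000.
\]
Let $h_1,h_2$ be obtained in this way from the initial and the final interval.
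Then $h_1^{-1}h_2$ moves $\gamma(0)$ by at most $2r+2\Delta R<AR/8$, so
$h_1=h_2$. Hence $k=gh_1$ moves both ends of $\gamma$ by at most $r$. We must
show that $k=1$.

Suppose that $k\neq1$ is not hyperbolic. By Lemma \ref{shift} it moves
$\gamma(t)$ by at most $34\delta$ for $2r\leq t\leq\Delta R-3r$. So the elements
$\varphi(\nu(t))^{-1}k\varphi(\nu(t))$ take $O(1)$ values, while the number of
values of $\varphi(\nu(t))$ tends to infinity with $R$. Thus $k$ commutes with a
nontrivial element of $F_i$. That element is hyperbolic, contrary to (a) and
(b).

Suppose that $k$ is hyperbolic. By Lemmas \ref{finite} and \ref{powers}, some
power $k_1$ of $k$ satisfies $\delta\leq\|k_1\|\leq r$ and moves the ends of
$\gamma$ by at most $r+O(1)$. Take a power $k_2$ of $k_1$ with
$r\leq\|k_2\|\leq2r$. By Lemma \ref{powers} it moves the ends by at most
$r+O(1)+7\|k_2\|\leq16r$. By Lemma \ref{shift} it shifts the middle part of
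$\gamma$ by some $\tau$ with $r-26\delta\leq|\tau|\leq16r$. Let $J$ be the
central interval of length $\alpha R$. Then $J$ and $J+\tau$ are disjoint. So
$p_J$ and $p_{J+\tau}$ project to short paths without a common edge, and their
labels are related by $\sim$. This contradicts (R2). \qed

Geodesics of a Schottky group are too repetitive to be read in the graphs. It is
essential below that $B_1$ does not depend on $D$ or $m$.

\begin{lemma}\label{avoid}{\sf (Schottky pairs avoid the graphs)}
Let $(u,v)$ be a pair in $G$ which is $L$-Schottky at $o$, where
\[
20B\max_i\ell_i\leq L\leq BR.
\]
Let $w\in\langle u,v\rangle$. Then no subsegment of $[o,wo]$ of length $B_1R$
has both ends near a translate $gW_i$.
\end{lemma}

\proof Suppose that there is such a subsegment. After conjugation we have $g=1$,
and we read the subsegment in $\calt_i$. For each of the four letters $s$ fix a
midpoint of $[o,so]$ and a nearest point $c_sx_0$ of the orbit $Gx_0$. Use the
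notation of Lemma \ref{schottky}, with $z_j$ the translates of these midpoints,
and put $g_j=s_1\cdots s_{j-1}c_{s_j}$. When $\gamma(t_j)$ lies in the
subsegment, $z_j$ is near $\varphi(\nu(t_j))x_0$, and hence so is $g_jx_0$. The
bounds here do not depend on $u,v$. The increment
\[
g_j^{-1}g_{j+1}=c_{s_j}^{-1}s_jc_{s_{j+1}}
\]
depends only on $(s_j,s_{j+1})$, for which there are 12 possibilities.

Divide the subsegment into $10^4$ intervals of length $10BR$. To each interval
assign the set of those $(s_j,s_{j+1})$ for which it contains $t_j$ and
$t_{j+1}$. Since $10^4>2^{12}$, two intervals $J,J'$ get the same set. Let
$t_a,t_b$ be the first and the last $t_j$ in $J$. Then $t_b-t_a\geq6BR$ and
$b-a\leq20BR/L\leq n_i$. The label of $p_{[t_a,t_b]}$ is $\sim g_a^{-1}g_b$,
which is a product of $b-a$ increments. Each of them also occurs in $J'$, so it
is $\sim$ the label of a subpath of $p_{J'}$. The two paths project to parts of
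one short path and have no common edge. This contradicts (R2). \qed

\section{Uniform free subgroups in the quotient}

We first recall geometric small cancellation theory. A subset $Y$ of a
$\delta$-hyperbolic geodesic space $X$ is {\sf strongly quasiconvex} if every
$x\in X$ is within $(y\cdot y')_x+2\delta$ of $Y$ for all $y,y'\in Y$, and the
path metric of $Y$ exceeds the metric of $X$ by at most $8\delta$. Let $G$ act
on $X$, and let $\calq$ be a $G$-invariant family of pairs $(H,Y)$, where $Y$ is
strongly quasiconvex and $H$ is a subgroup preserving $Y$. Let $K$ be the normal
subgroup generated by the groups $H$.

The {\sf cone-off} $\dot X$ is the length space obtained by attaching to $X$ a
hyperbolic cone of radius $\rho$ over each $Y$. For $x,y\in X$ we have
$|x-y|_{\dot X}\leq|x-y|_X$ and, with $\psi(r)=\pi\sinh(r/2)$,
\begin{equation}\label{psi}
|x-y|_X\leq\psi(|x-y|_{\dot X})\qquad\hbox{if }|x-y|_{\dot X}<2\rho.
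\end{equation}
The following theorem is due to T.~Delzant and M.~Gromov \cite{DG}, and in this
generality to R.~Coulon. See \cite[Propositions 3.15, 6.7]{Cou1} and
\cite[Section 5]{Cou2}; the statements are collected in the small cancellation
theorem of \cite{Cou3}.

\begin{theorem}\label{sc}
There are absolute positive constants $\delta_0,\delta_1,\rho_0$ and
$\Delta_0\leq1$ with the following property. Let $\delta\leq\delta_0$ and
$\rho\geq\rho_0$. Suppose that for distinct members of $\calq$ the
$5\delta$-neighbourhoods of the sets $Y$ intersect in diameter at most
$\Delta_0$, and that all nontrivial elements of the groups $H$ have translation
length at least $10\pi\sinh\rho$. Then $\bar X=\dot X/K$ is a
$\delta_1$-hyperbolic length space and $K$ acts freely on $X$. For $x\in X$ the
projection maps the open ball of radius $\rho/20$ about $x$ in $\dot X$
isometrically onto the corresponding ball about $\bar x$.
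\end{theorem}

We now fix the constants, in the following order. Put
\begin{gather*}
\delta_2=\delta_1+10,\qquad \sigma_1=21\psi(640\delta_2)+514\delta_2,\qquad
\lambda_1=c_0\sigma_1,\\
B=2\cdot10^6\psi(5\lambda_1),\qquad B_1=10^5B.
\end{gather*}
Consider maps $\gamma$ from an interval to a geodesic $\delta_2$-hyperbolic
space such that $|\gamma(t)-\gamma(t')|\leq|t-t'|+1$. By the local-to-global
property there are $\Lambda_1,c_2\geq1$ such that, if
\begin{equation}\label{local}
|t-t'|\leq(B_1+4)(|\gamma(t)-\gamma(t')|+1)
\end{equation}
holds whenever $|t-t'|\leq\Lambda_1$, then
$|t-t'|\leq c_2(|\gamma(t)-\gamma(t')|+1)$ holds for all $t,t'$. Put
$\rho=\rho_0+1000(\lambda_1+\Lambda_1)$ and $T=10\pi\sinh\rho$. All these
constants are absolute. Finally, given $N_0,D_0$, put
\[
D=\max\{D_0,3c_2\},\quad m=m(3D,B,T,\Delta_0),\quad
N=\max\{N_0,\lceil2\cdot10^8Bm\rceil\}.
\]

\begin{definition}{\rm
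A pair $(a,b)$ in a group is {\sf $q$-rigid}, with {\sf witnesses}
$y_1,\dots,y_m$, if the $y_j$ are words of length at most $3mN$ in $a,b$, and
some $6$-regular Ramanujan graph has a labelling by the $y_j^{\pm1}$ which
satisfies (R3) and in which every closed path has trivial label in the group.}
\end{definition}

This property is preserved by conjugation and by passing to quotients. An action
with cusps is {\sf uniform outside} a finite set $\calf$ of pairs if the group is
nonelementary and every nonelementary pair is either $(N,D)$-free or conjugate
to a member of $\calf$.

\begin{theorem}\label{step}
Let $(G,X,\calp)$ be uniform outside $\calf$. Let $\cala$ be a finite set of
nonelementary pairs, and let $q\geq1$. There are a quotient $\bar G$ of $G$, an
action with cusps $(\bar G,X',\bar\calp)$, and a finite set $\bar\calf$ of pairs
such that:

1) the members of $\calp$ embed in $\bar G$, and $\bar\calp$ consists of their
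images;

2) the new action is uniform outside $\bar\calf$, with the same $N$ and $D$;

3) $\bar\calf$ is the union of the image of $\calf$ and a nonempty set of
$q$-rigid pairs, whose first two witnesses form nonelementary pairs;

4) each pair in $\cala$ generates $\bar G$ and is conjugate in $\bar G$ to a
member of $\bar\calf$.
\end{theorem}

\proof {\sf The relations.} Choose $\sigma$ by Lemma \ref{sigma}. For each
$(a,b)\in\cala$ and each $s$ in a finite generating set of $G$, take a tuple of
the second kind from Lemma \ref{tuples}, with $U=\langle a,b\rangle$.

Call a pair {\sf new} if it is nonelementary and not conjugate into $\calf$. For
a representative of each of the finitely many classes of new pairs of size less
than $c_0\sigma$, choose a $D$-straight pair $(u,v)$ of words of length at most
$N$. Now choose $\lambda\geq c_0\sigma$ larger than all the speeds chosen so far
and than the sizes of the pairs in $\cala$. We also take it larger than the size
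of some new pair; new pairs exist by Lemma \ref{tuples}. For a representative of
each class of new pairs with size in $[c_0\sigma,\lambda]$, take $(u,v)$ from
Lemma \ref{large} with $n=10^6$.

To each of these finitely many pairs $(u,v)$ we attach the tuple of the first
kind
\[
y_j=u^jv^mu^j,\qquad j=1,\dots,m.
\]
A reduced word of length $t$ in the $y_j$ has length between $mt$ and $3mt$ in
$u,v$, because the blocks $v^{\pm m}$ never cancel. So all our tuples are
$3D$-straight, with speeds $\ell_i\leq2\cdot10^6m\lambda$. Put
\[
L_0=4\cdot10^7Bm\lambda\ \geq\ 20B\max_i\ell_i.
\]

Apply Section \ref{random} with the numbers $3D,B,T,\Delta_0$. Let $Y_i$ be the
closed $C_1$-neighbourhood of $W_i$, where $C_1=O(1)$ is such that $Y_i$
contains all geodesics between points of $W_i$. Then $Y_i$ is strongly
quasiconvex for the hyperbolicity constant $C_1+2\delta$. Let $\calq$ consist of
the pairs $(gH_ig^{-1},gY_i)$. By Lemma \ref{overlap} the stabilizer of $Y_i$ is
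$H_i$. Let $X_R$ be $X$ with the metric divided by $R$. For large $R$, Lemmas
\ref{embedtree} and \ref{overlap} show that Theorem \ref{sc} applies to $X_R$.
We denote the resulting spaces by $\dot X$ and $\bar X$.

Put $\bar G=G/K$. Let $X'$ be the graph with vertex set $\bar X$ in which points
at distance less than 1 are joined by an edge of length 1. On vertices, its
metric exceeds that of $\bar X$ by an amount between 0 and 1. So $X'$ is
geodesic and $\delta_2$-hyperbolic. Let $\bar\calf$ consist of the images of
$\calf$ and of the chosen representatives. The latter are $q$-rigid in $\bar G$.
The relation given by a cycle puts $y_0$, and hence $s$, in the image of $U$.
This proves 4).

\medskip
{\sf Lifting.} We use three observations.

(L1) If $\bar g\neq1$ moves a point of $X'$ by at most $r\geq3$, then this point
is within $2r$ of the image of $X$. Otherwise a preimage of $\bar g$ would keep
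some point inside its open cone. It would then stabilize the cone and lie in
$K$.

(L2) Let $x\in X$, and let $\bar g$ move $\bar x$ by at most $r<\rho/20$. By
Theorem \ref{sc}, exactly one preimage of $\bar g$ moves $x$ by less than
$\rho/20$ in $\dot X$. We call it the {\sf small lift} at $x$. It moves $x$ by
at most $r$ in $\dot X$, and by at most $\psi(r)$ in $X_R$.

(L3) Two points of $X$ at distance $d$ in $\dot X$ are joined by a chain in $X$
consisting of at most $d+1$ steps of $X_R$-length less than 2 and at most $d+1$
steps with both ends in one set $Y$. To see this, cut an almost shortest path
into $\lfloor d\rfloor+1$ pieces of length less than 1. Replace each cut point
inside a cone by the points where the path enters and leaves that cone, and use
(\ref{psi}) and $\psi(1)<2$.

\medskip
{\sf The new action has cusps.} The sets $Y$ have uniformly bounded images in
$X/K$. So by (L3) the elements of $\bar G$ which move $\bar x_0$ a bounded
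distance have preimages which move $x_0$ a bounded distance in $X$. Hence the
action is proper.

A nonhyperbolic element of $G$ moves some point of $X_R$ by at most 1 (Lemma
\ref{powers}). It is therefore the small lift of its image at that point, and
this image is trivial only if the element is. This gives 1).

For (a) it suffices to show that nontrivial nonhyperbolic elements $g,g'$ with
the same image $\bar g$ are conjugate by an element of $K$. Let them move $x$
and $x'$ respectively by at most 1 in $X_R$. By Lemma \ref{shift}, $\bar g$
moves all points of a geodesic $[\bar x,\bar x']\subset X'$ by at most
$10\delta_2$. By (L1) there is a chain from $\bar x$ to $\bar x'$ in the image
of $X$, with steps at most $41\delta_2$, whose points are moved by at most
$50\delta_2$. Lift it to a chain with the same bound on the steps, going from
$x$ to $kx'$ for some $k\in K$. By uniqueness, the small lifts of $\bar g$ at
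consecutive points agree. Hence $g=kg'k^{-1}$.

For (b), images of nonhyperbolic elements are clearly nonhyperbolic. Conversely,
let $\bar g\neq1$ be nonhyperbolic and $n\geq1$. By Theorem \ref{bochi} and (L1)
there is $x\in X$ such that $\bar g,\dots,\bar g^n$ move $\bar x$ by at most
$5(c_1+1)\delta_2\leq\lambda_1$. By uniqueness and induction, their small lifts
at $x$ have the form $g,\dots,g^n$. So $n\|g\|\leq\psi(\lambda_1)R$. For large
$n$, Lemma \ref{finite} shows that $g$ is not hyperbolic. It therefore lies in a
member of $\calp$.

For (c), the cones lie in a bounded neighbourhood of $Gx_0$ in $\dot X$. So a
vertex of $X'$ far from the orbit lifts to a point $x\in X$ far from the orbit
and from all cones. Elements moving that vertex by at most $r$ have preimages
moving $x$ by less than $r+1$, along paths which stay in $X$. Now use (c) for
$G$.

By Lemma \ref{elem}, images of elementary subgroups of $G$ are elementary.

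\medskip
{\sf The new action is $\sigma_1$-separated.} Suppose that a nonelementary pair
moves two points at distance $\sigma_1$ by at most $128\delta_2$. By (L1) it
moves two points $\bar x,\bar y$ of the image of $X$ by at most $640\delta_2$,
and their distance in $\bar X$ is within $513\delta_2$ of $\sigma_1$. Lift the
ball of radius $\rho/20$ about $\bar x$ to $\dot X$. The small lifts of the pair
at $x$ keep $y$ in this ball, so they move $x$ and $y$ by at most
$\psi(640\delta_2)$ in $X_R$. The distance from $x$ to $y$ in $X_R$ is at least
$21\psi(640\delta_2)+1$. For $R\geq\sigma$, Lemma \ref{separation} shows that
the lifted pair is elementary, a contradiction.

\medskip
{\sf Survival of Schottky pairs.} We claim that if $(u,v)$ is $L$-Schottky in
$X$ and $L_0\leq L\leq BR$, then its image is $3c_2$-straight in $X'$.

Let $\gamma=[o,wo]$ with $w\in\langle u,v\rangle$, parameterized by arc length
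in $X_R$. If two points of a set $Y$ have far apart projections to $\gamma$,
then the geodesic between them passes near both projections. By quasiconvexity,
the part of $\gamma$ between the projections is then near $Y$. So by Lemma
\ref{avoid} the projection of each $Y$ has $X_R$-diameter at most $B_1+1$. Also,
for large $R$, points at $X_R$-distance less than 2 have projections at distance
at most 3. Projecting the chains of (L3) to $\gamma$, we get
\[
|t-t'|\leq(B_1+4)\bigl(|\gamma(t)-\gamma(t')|_{\dot X}+1\bigr).
\]
Since $\Lambda_1<\rho/20$, the image of $\gamma$ in $X'$ satisfies
(\ref{local}). Thus, if $w$ has length $n$ in $u,v$, Lemma \ref{schottky} gives
\[
\frac{2L}{3c_2R}\,n-1\ \leq\ |\bar w\bar o-\bar o|_{X'}\ \leq\ \frac{2L}{R}\,n+1,
\]
and the claim follows.

For each tuple of the first kind, $\langle y_1,y_2\rangle$ contains an
$L$-Schottky pair with $L\geq L_0$ independent of $R$ (Lemma \ref{tuples}). So
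for large $R$ the image of $(y_1,y_2)$ is nonelementary. This proves 3), and
shows that $\bar G$ is nonelementary.

\medskip
{\sf Uniformity.} Let $(\bar a,\bar b)$ be a nonelementary pair which is not
conjugate into $\bar\calf$. If its size is at least $\lambda_1=c_0\sigma_1$, it
is $(N,D)$-free by Lemma \ref{large} applied in $X'$.

Otherwise (L1) and (L2) give a lift $(a,b)$ whose size in $X$ is at most
$\psi(5\lambda_1)R$. This lift is a new pair. Its size exceeds $\lambda$, since
every new pair of size at most $\lambda$ has its image conjugate into
$\bar\calf$. Apply Lemma \ref{large} in $X$. We get $g$ and $s$ with
\[
\lambda/2\leq\|g\|\leq2\psi(5\lambda_1)R.
\]
Let $n$ be the least integer with $n\geq10^6$ and $L=n\|g\|\geq L_0$. Then
$n\leq8\cdot10^7Bm+1$, so the words $g^n$ and $sg^ns^{-1}$ have length at most
$2n+2\leq N$. Also $L\leq\max\{10^6\|g\|,2L_0\}\leq BR$, provided that
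$R\geq2L_0$. By the claim, these two words form a $D$-straight pair in $X'$.
This proves 2). \qed

\section{Fixed points}

Let $\theta\geq2$ and $\eta,M>0$. We consider complete metric spaces $Z$ in which
any two points $x,y$ have a unique midpoint $x*y$, and which satisfy
\begin{gather}
|x*y-x'*y'|\leq\tfrac12\bigl(|x-x'|+|y-y'|\bigr),\label{bus}\\
|z-x*y|^\theta\leq\tfrac12\bigl(|z-x|^\theta+|z-y|^\theta\bigr)-\eta|x-y|^\theta,
\label{conv}\\
\E_{\nu,\nu'}|f(\nu)-f(\nu')|^\theta\leq
M\,\E_{\rm edges}|f(\nu)-f(\nu')|^\theta.\label{poinc}
\end{gather}
In (\ref{poinc}), $f$ is any map from the vertices of a $6$-regular Ramanujan
graph to $Z$. The first average is over all pairs of vertices and the second
over adjacent pairs.

Hilbert spaces and Hadamard manifolds satisfy these conditions with $\theta=2$,
$\eta=1/4$, $M=8$. For Hilbert spaces the spectral gap gives (\ref{poinc}) with
$M=4$. For a manifold one composes $f$ with the inverse of the exponential map
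at the barycentre of $f$, which is 1-Lipschitz and preserves distances to the
barycentre \cite{Wang}. The space $L^p$ satisfies the conditions with
$\theta=\max\{p,2\}$ and with $\eta,M$ depending only on $p$. See \cite{BCL} for
(\ref{conv}) and \cite{Mat,NS} for (\ref{poinc}).

The next lemma is a quantitative form of the fixed point theorem for random
groups \cite{Gromov,Sil,NS,IKN}.

\begin{lemma}\label{fp}{\sf (Rigid pairs have nearby fixed points)}
There are $q$ and $C$, depending only on $\theta,\eta,M$, with the following
property. If $y_1,\dots,y_m$ are the witnesses of a $q$-rigid pair of isometries
of $Z$, then for every $z\in Z$ they have a common fixed point within
$C\max_j|y_jz-z|$ of $z$.
\end{lemma}

\proof Let $w_t$ be a product of $t$ independent uniform letters $y_j^{\pm1}$.
Put $e_t(z)=\E|w_tz-z|^\theta$ and $e=e_1^{1/\theta}$. The function $e$ is
2-Lipschitz, and $e_t^{1/\theta}\leq te$.

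Closed paths have trivial labels, so $f(\nu)=\varphi(\nu)z$ is well defined on
the graph. A path labelled $w$ has its ends sent to points at distance $|wz-z|$.
Each end of a uniformly chosen nonbacktracking path of length $t$ is a uniform
vertex. Comparing both ends with an independent vertex, and using (\ref{poinc})
and (R3), we get
\begin{equation}\label{upper}
e_t(z)\leq2^{\theta+2}Me_1(z),\qquad t\leq q.
\end{equation}

Fix $z$ and $t$, and let $\Phi(x)=\E|x-w_tz|^\theta$. By (\ref{conv}), $\Phi$
attains its minimum at some point $b$, and
$\Phi(x)\geq\Phi(b)+2\eta|x-b|^\theta$. The elements $w_t$ and $w_t^{-1}$ have
the same distribution, so averaging over $x=w_t^{-1}z$ gives
$e_{2t}(z)\geq(1+2\eta)\Phi(b)$. Put $z'=z*b$. By (\ref{bus}),
$|z'-w_tz'|\leq\frac12(|z-w_tb|+|b-w_tz|)$. Therefore
\[
e_t(z')\leq\Phi(b)\leq\frac{e_{2t}(z)}{1+2\eta},\qquad
|z'-z|\leq\tfrac12\bigl(\Phi(z)^{1/\theta}+\Phi(b)^{1/\theta}\bigr)\leq te(z).
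\]

Take $q=2^k$ with $(1+2\eta)^k\geq2^{2\theta+2}M$, and apply this successively
with $t=q/2,q/4,\dots,1$. By (\ref{upper}) we reach a point $z''$ with
$e(z'')\leq e(z)/2$. Since $e$ is 2-Lipschitz, $|z''-z|\leq C'e(z)$, where $C'$
depends only on $q$. The iterates of $z\mapsto z''$ converge to a point with
$e=0$ within $2C'e(z)$ of $z$. \qed

\noindent{\bf Proof of Theorems \ref{embed}, \ref{quot} and \ref{fixed}.}
Suppose that a nonelementary group $G$ acts with cusps and that all its
nonelementary pairs are $(N_0,D_0)$-free. Enumerate the elements of $G$. Let
$q_0,C_0$ be given by Lemma \ref{fp} for $\theta=2$, $\eta=1/4$, $M=8$. Starting
from $G_0=G$ and $\calf_0=\emptyset$, we obtain $G_{n+1},\calf_{n+1}$ from
$G_n,\calf_n$ by Theorem \ref{step}. We take $q=q_0+n$ and let $\cala$ consist
of:
\begin{itemize}
\item the pairs of the first $n$ elements that are nonelementary in $G_n$;
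\item the pairs of first two witnesses produced by the previous step;
\item a nonelementary pair in the normal closure of each of the first $n$
elements that is nontrivial in $G_n$ (Lemma \ref{elem}).
\end{itemize}

Let $\Gamma$ be the direct limit. It is generated by two elements. It is
infinite, since a finite group is finitely presented and would coincide with
some $G_n$. It is simple, by the third item. The members of $\calp$ embed in
$\Gamma$. A nontrivial element of finite order in $\Gamma$ comes from one in some
$G_n$, so it lies in the image of a member of $\calp$. If $\calp$ is empty, the
elementary subgroups of every $G_n$ are cyclic, so any two noncommuting elements
generate $\Gamma$. Let $\calf_\infty$ be the union of the images of the sets
$\calf_n$ in $\Gamma$. Each of its members is $q_0$-rigid, and by the second
item its witnesses generate $\Gamma$.

Let $S$ be a finite generating set of $\Gamma$, and lift it to $G$. For large
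$n$ the lift generates $G_n$, and $S\cup S^2$ lies among the first $n$ elements.
By Lemma \ref{elem} and the first item, some pair in $S\cup S^2$ is conjugate in
$\Gamma$ to a member of $\calf_\infty$. Its witnesses are words of length at
most $6mN$ in $S$. Let $\pi$ be a unitary representation without nonzero
invariant vectors, and let $\xi$ be a unit vector. The only fixed point of
$\Gamma$ is $0$, so Lemma \ref{fp} gives
$1\leq6mNC_0\max_{s\in S}\|\pi(s)\xi-\xi\|$. Hence
\begin{equation}\label{final}
\kappa(\Gamma)\geq\frac{1}{6mNC_0},
\end{equation}
and this bound depends only on $N_0$ and $D_0$.

The same argument proves the assertion of Theorem \ref{fixed} for Hadamard
manifolds. For $L^p$, let $q$ be the number required by Lemma \ref{fp}. At least
one member of $\calf_\infty$ is $q$-rigid, and so are all but finitely many.
Each of the exceptional members generates $\Gamma$, so a fixed $q$-rigid member
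is given by words of bounded length in it. Thus for every $S$ a conjugate of a
$q$-rigid member of $\calf_\infty$ has bounded length in $S$, and Lemma \ref{fp}
applies.

By Lemma \ref{start}, the construction applies to the groups of Theorem
\ref{quot}, which is thereby proved.

For Theorem \ref{embed}, embed $P$ in an infinite finitely generated group $Q$
whose elements of finite order are conjugate into $P$; the embedding of
\cite{HNN} has this property. Put $G=Q*Q$, and let $\calp$ consist of the
conjugates of the two factors. For each coset of each factor take the
combinatorial horoball over the Cayley graph of $Q$. Every $g\in G$ then appears
as a vertex in two horoballs, and we join these two vertices by an edge of
length $\Lambda$. The resulting space $X$ is a tree of horoballs. Combinatorial
horoballs are hyperbolic with an absolute constant \cite[Section 3]{GM}, so $X$
is $\delta$-hyperbolic for an absolute $\delta\geq1$, whatever $\Lambda$ is.
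Take $\Lambda=c_0\delta$.

Collapsing the horoballs maps $X$ onto the Bass--Serre tree with edges of length
$\Lambda$, without increasing distances. Elements not conjugate into a factor
are therefore hyperbolic, while for $g$ in a factor $|g^n|$ grows at most
logarithmically. This is (b), and properness, (a) and (c) are clear. The
elements moving a given point by less than $\Lambda$ fix a vertex of the tree
nearest to its image, since distinct vertices in one orbit are at least
$2\Lambda$ apart. So every nonelementary pair has size at least $c_0\delta$, and
the action is $\delta$-separated. By Lemma \ref{large} we may take
$N_0=2\cdot10^6+2$ and $D_0=3$. The bound (\ref{final}) is then absolute. \qed

\end{document}
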